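# Random hypergraph 2-coloring beyond condensation: the exact free energy and the colorability threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For large $k$ and every average degree $d\le 2^{1.00001k}$, we determine the free energy of random hypergraph 2-coloring at every positive temperature, including the whole condensed phase. It is given by the one-step replica symmetry breaking (1RSB) formula at an explicit fixed point. We deduce the ground state energy, and we show that the 2-colorability threshold equals the survey propagation prediction. The same results hold for random NAE-$k$-SAT.

## 1. Introduction

Let $G_n$ be the random $k$-uniform hypergraph on $n$ vertices with edge probability $d/\binom{n-1}{k-1}$. Let $H(\sigma)$ count the monochromatic edges under $\sigma\in\{\pm1\}^n$, and put
$$Z_\beta=\sum_\sigma e^{-\beta H(\sigma)},\qquad \Phi(\beta)=\lim_n\tfrac1n\mathbb E\ln Z_\beta,\qquad E_*(d)=\lim_n\tfrac1n\mathbb E\min H=-\lim_{\beta\to\infty}\frac{\Phi(\beta)}\beta .$$
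The limits exist by the interpolation method of [BGT]; see [BCR, §1.1]. Write $q=2^{1-k}$ and $b=1-e^{-\beta}$. The first moment bound is $\Phi\le\Phi_{\rm ann}:=\ln2+\frac dk\ln(1-qb)$.

### Previous results

* Bapst, Coja-Oghlan and Raßmann [BCR] treat large $k$ and $d/k\le2^{k-1}\ln2+O(1)$. They locate the condensation point, where $\Phi$ leaves $\Phi_{\rm ann}$, up to $o_k(1)$. Beyond it they prove only $\Phi<\Phi_{\rm ann}$.
* The condensation point was characterized exactly by a variational problem in [CKPZ]. Gu [Gu] evaluated it in some cases with small $k$.
* Panchenko [P1] and OpenAI [O1] proved the Mézard–Parisi formula for several diluted models. Their lower bound covers the present model. The formula is an infimum over hierarchies of unbounded depth, and it identifies neither the depth needed nor an optimizer.
* For large $k$, the 1RSB free energy is known for random *regular* NAE-SAT at $\beta=\infty$ [SSZ]. The satisfiability threshold is known for that model [DSS1] and for $k$-SAT [DSS2].
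* Zakharov [Z] proved that the thresholds for 2-colorability and NAE-$k$-SAT exist, and that the first is at most the second. The second is at edge density $2^{k-1}\ln2-\frac{\ln2}2-\frac14+o_k(1)$ [CP]. The first is at least $2^{k-1}\ln2-\ln2-o_k(1)$ [CZ].

### New results

Throughout, **$k\ge k_0$ and $0<d\le2^{1.00001k}$**, where $k_0$ is an absolute constant that we do not compute. Put
$$\lambda=dq,\qquad\rho=\lambda/k,\qquad J(y)=\rho\,\bigl(1-(1+y)e^{-y}\bigr).$$
The function $J$ increases from $0$ to $\rho$.

Fix $\beta$ and $m\in(0,1]$. For $x\in[0,1]$ write $x(+)=x$ and $x(-)=1-x$. A *survey* is a probability measure on $[0,1]$. It is *symmetric* if it is invariant under $x\mapsto1-x$. For $s=\pm$ and an array $(x_{aj})_{a\le D,\,j<k}$, define
$$f_s(x_1,\dots,x_{k-1})=\Bigl(1-b\prod_jx_j(s)\Bigr)^m,\qquad F_s=\prod_{a\le D}f_s(x_{a1},\dots,x_{a,k-1}),$$
$$\|F\|=\bigl(F_+^{1/m}+F_-^{1/m}\bigr)^m,\qquad x(F)=(F_+/\|F\|)^{1/m}.$$
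Given surveys $Q_{aj}$ and $Q_1,\dots,Q_k$, put
$$z_v=\int\|F\|\prod_{a,j}dQ_{aj},\qquad z_e=\int\Bigl(1-b\sum_s\prod_{j\le k}x_j(s)\Bigr)^m\prod_jdQ_j .$$
Let $\mathsf T((Q_{aj}))$ be the law of $x(F)$ under $z_v^{-1}\|F\|\prod dQ_{aj}$.

Now let $D$ be Poisson$(d)$ and let the surveys be i.i.d. with law $\pi$. Write $\mathsf T\pi$ for the law of $\mathsf T((Q_{aj}))$, and set
$$\mathcal P(\pi)=\mathbb E\ln z_v-\frac{d(k-1)}k\,\mathbb E\ln z_e .$$
This is the 1RSB functional of [MP]. Let $\pi_0$ be the point mass at $Q^\circ=\frac12(\delta_0+\delta_1)$, and let $\pi_{\ell+1}=\mathsf T\pi_\ell$.

**Theorem 1.** Let $0<\beta<\infty$.

(a) If $J(m\beta)\ge2/3$, then $\pi_\ell$ converges to a fixed point $\pi_*$ of $\mathsf T$. Write $\mathcal F(m,m\beta)=\mathcal P(\pi_*)$.

(b) If $J(\beta)<2/3$, then $\Phi(\beta)=\Phi_{\rm ann}(\beta)$. Otherwise
$$\Phi(\beta)=\min\Bigl\{\frac{\mathcal F(m,m\beta)}m:\ 0<m\le1,\ J(m\beta)\ge\tfrac23\Bigr\}.$$

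All the surveys involved are symmetric, so $\mathcal F(1,\beta)=\Phi_{\rm ann}(\beta)$. The condensed phase is therefore exactly the region where $m=1$ is not a minimizer.

**Theorem 2.** Let $\rho>2/3$ and define $y_-$ by $J(y_-)=2/3$. Then $\mathcal F$ extends continuously to $[0,1]\times[y_-,\infty]$, and
$$E_*(d)=-\inf_{y_-\le y<\infty}\mathcal F(0,y)/y .$$

For the threshold, let $X^{(0)}=1/2$. Given i.i.d. copies $X_{aj},X_j$ of $X^{(\ell)}$, put $P_i=\prod_{a\le D}(1-i\prod_{j<k}X_{aj})$ for $i=1,2$, and
$$X^{(\ell+1)}=\frac{P_1-P_2}{2P_1-P_2},\qquad\Sigma_\ell(d)=\mathbb E\ln(2P_1-P_2)-\frac{d(k-1)}k\,\mathbb E\ln\Bigl(1-2\prod_{j\le k}X_j\Bigr).$$
This is the survey propagation recursion.

**Theorem 3.** For $\rho>2/3$ the limit $\Sigma(d)=\lim_\ell\Sigma_\ell(d)$ exists. Let $d_*=\inf\{d:\rho>2/3,\ \Sigma(d)<0\}$. If $d<d_*$, then $G_n$ is 2-colorable with high probability (w.h.p.). If $d>d_*$, then w.h.p. every coloring has $\Omega(n)$ monochromatic edges.

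**All three theorems hold, with the same formulas, for random NAE-$k$-SAT with $dn/k$ clauses.** In particular the two thresholds coincide for large $k$.

Some upper bound on $d$ is expected to be necessary. In regular NAE-SAT the 1RSB ground state formula fails at clause density of order $4^k/k^3$ [BSZ].

### Method and credits

The upper bound is the interpolation of [FL, PT]. For the lower bound we weight each cluster by the $m$-th power of its partition function, as in [MP, SSZ], and apply the cavity scheme of [ASS] to the resulting sum. The main step is Proposition 4.3, which shows that the cavity equations contract to $\pi_*$ whenever no cluster dominates. Continuity in $m$ then gives the free energy.

Rigid cores go back to [CZ, BCR] in this model, and an $L^2$ contraction for survey propagation appears in [DSS2]. Section 7 adapts Carenini's clause comparison [C], the deletion argument of [O2] as presented in [P2], and the equivalence classes of [Z].

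## 2. Preliminaries

Set $\varepsilon=e^{-k/25000}$ and $\eta=\varepsilon^4$. Then $k^{10}\lambda\le\varepsilon^{-1/4}$. In Sections 2–4, $C$ and the constants in $O(\cdot)$ are absolute, except in asymptotics in $n$. The abbreviation w.e.h.p. means with probability $1-e^{-\Omega(n)}$.

Unless stated otherwise, each $k$-set receives Poisson$(p)$ edges, where $p\binom{n-1}{k-1}\to d$. We also use $\lfloor dn/k\rfloor$ or Poisson$(dn/k)$ independent uniform $k$-tuples. These models and the binomial one can be coupled to differ in $o(n)$ edges on average, so they have the same $\Phi$ and $E_*$. By Azuma's inequality and Poisson tail bounds, a quantity that changes boundedly when an edge is added is w.e.h.p. within $\delta n$ of its mean, for each $\delta>0$.

Let $A(y)=\ln2-\rho(1-e^{-y})$. Then $0\le A-\Phi_{\rm ann}=O(\rho q)$ and $A-yA'=\ln2-J$. Comparing derivatives gives
$$\rho(1-e^{-y/2})^2\ge J(y)/2,\qquad\rho(1-e^{-y})^2\le2J(y)\le\rho y(1-e^{-y}).\tag{2.1}$$

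Let $\mathcal H$ be the binary entropy, so $\mathcal H(u)\le\ln2-(1-2u)^2/2$. Let $\omega(u)=u^k+(1-u)^k$. We use
$$\mathcal H(u)-\tfrac13(1-\omega(u))\le\begin{cases}e^{-k/6},&0\le u\le k^{-1/2},\\-\varepsilon,&\varepsilon\le u\le k^{-1/2},\end{cases}\tag{2.2}$$
$$\omega(u)-q\le(1-2u)^2/10\qquad(k^{-1/2}\le u\le1/2).\tag{2.3}$$
For (2.2), use $\mathcal H(u)\le u\ln(e/u)$ and $1-\omega(u)\ge\frac12\min(ku,1)$. For (2.3), use $\omega'(1/2)=0$ and $\omega''=o_k(1)$ on that range.

**Lemma 2.1.** Let $\sigma,\tau$ be at Hamming distance $un$ and let $t\ge0$. Then
$$\mathbb Ee^{-t(H(\sigma)+H(\tau))}\le e^{-nL_t(u)+o(n)},\qquad L_t(u)=\rho\bigl[1-e^{-2t}+(1-e^{-t})^2(1-\omega(u))\bigr].$$
In particular $\mathbb Ee^{-yH(\sigma)}\le2^{-n}e^{nA(y)+o(n)}$.

*Proof.* Let $\chi,\chi'$ indicate that a uniform tuple is monochromatic under $\sigma,\tau$. Then
$$1-e^{-t(\chi+\chi')}=\tfrac12(1-e^{-2t})(\chi+\chi')+\tfrac12(1-e^{-t})^2|\chi-\chi'|.$$
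By convexity, $\mathbb E\chi,\mathbb E\chi'\ge q$. Suppose the tuple has $j$ entries in the disagreement set, with $0<j<k$. Then $\chi\ne\chi'$ exactly when $\sigma$ is constant on those entries and constant on the others. This has conditional probability at least $2^{1-j}2^{1-k+j}=2q$. Now use independence of the edges. ∎

By (2.1),
$$\ln2-L_{y/2}\le A(y)-\tfrac12J(y)(1-\omega),\qquad 2\ln2-L_y\le2A(y)+2J(y)\,\omega.\tag{2.4}$$

**Lemma 2.2.** If $J(\beta)\le\ln2-\eta^2/2$, then $\Phi(\beta)=\Phi_{\rm ann}(\beta)$.

*Proof.* Take $n$ even and $M=\lfloor dn/k\rfloor$ tuples. Let $Z'$ be the part of $Z_\beta$ coming from exactly balanced $\sigma$ with $H(\sigma)\ge Mqe^{-\beta}$. The law of large numbers for the tilted binomial gives $\mathbb EZ'=e^{n\Phi_{\rm ann}+o(n)}$.

We bound the exponential rate of the contribution of pairs at distance $un$ to $\mathbb EZ'^2/(\mathbb EZ')^2$. By symmetry assume $u\le1/2$.

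For $u\ge k^{-1/2}$, drop the energy restriction. The rate is at most
$$\mathcal H(u)-\ln2+\frac dk\ln\Bigl(1+\frac{qb^2(\omega(u)-q)}{(1-qb)^2}\Bigr),$$
which is at most $0$ by (2.1) and (2.3).

For $u\le k^{-1/2}$, the restriction bounds the weight of a pair by $e^{-\beta Mqe^{-\beta}}e^{-\beta(H(\sigma)+H(\tau))/2}$. By (2.4) and (2.2), the rate is at most
$$\mathcal H(u)-(\ln2-J(\beta))-\tfrac12J(\beta)(1-\omega(u))+O(\rho q)\le e^{-k/6}-\eta^2/4+O(\rho q)<0.$$

Hence $\mathbb P(Z'\ge\mathbb EZ'/2)\ge e^{-o(n)}$ by the Paley–Zygmund inequality. Concentration of $\ln Z_\beta$ finishes the proof. ∎

**Lemma 2.3.** For every $m\in(0,1]$ and every $\pi$, we have $\Phi\le\mathcal P(\pi)/m$. If $\pi$ is supported on symmetric surveys, every limit point of the NAE-SAT free energy lies in $[\Phi,\mathcal P(\pi)/m]$.

*Proof.* By continuity assume $m<1$. Let $(v_\gamma)$ be Poisson–Dirichlet weights with parameter $m$. They satisfy $\mathbb E\ln\sum_\gamma v_\gamma X_\gamma=m^{-1}\ln\mathbb EX_1^m$ for i.i.d. $X_\gamma$ bounded away from $0$ and $\infty$; see [PT].

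For $t\in[0,1]$, weight a pair $(\gamma,\sigma)$ by $v_\gamma$ times the following factors:

* Poisson$(tdn/k)$ ordinary edge factors on uniform tuples;
* Poisson$((1-t)dn)$ factors $1-b\prod_{j<k}x_{j\gamma}(\sigma_v)$, with $v$ uniform;
* Poisson$(td(k-1)n/k)$ factors $1-b\sum_s\prod_{j\le k}x_{j\gamma}(s)$.

Each factor has its own surveys $Q_j\sim\pi$. Given these, the $x_{j\gamma}\sim Q_j$ are independent. Let $\phi(t)$ be the expected logarithm of the total weight, divided by $n$. Then
$$\phi(0)=\tfrac1m\mathbb E\ln z_v,\qquad\phi(1)=\tfrac1n\mathbb E\ln Z_\beta+\tfrac{d(k-1)}{km}\mathbb E\ln z_e.$$

Take $l$ replicas $(\gamma_i,\sigma^i)$ from the Gibbs measure and $\mathbf s\in\{\pm\}^l$. Let $U_{\mathbf s}$ be the fraction of vertices with color pattern $\mathbf s$. Let $V_{\mathbf s}=\mathbb E\prod_ix_{\gamma_i}(s_i)$, for a fresh array $(x_\gamma)$. Poisson differentiation and the series for $\ln(1-x)$ give
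$$\phi'(t)=-\frac dk\sum_{l\ge1}\frac{b^l}l\,\mathbb E\sum_{\mathbf s}\bigl(U_{\mathbf s}^k-kU_{\mathbf s}V_{\mathbf s}^{k-1}+(k-1)V_{\mathbf s}^k\bigr)\le0 .$$

For NAE-SAT with symmetric surveys we have $V_{\mathbf s}=V_{-\mathbf s}$. The same formula then holds with $\tilde U_{\mathbf s}=(U_{\mathbf s}+U_{-\mathbf s})/2$ in place of $U_{\mathbf s}$. Finally $\sum\tilde U_{\mathbf s}^k\le\sum U_{\mathbf s}^k$, so the same expansion shows that replacing edges by randomly signed clauses does not decrease the free energy. ∎

Thus Theorems 1 and 2 for NAE-SAT follow from the coloring case.

## 3. Clusters

In this section assume $J(\beta)>\ln2-\eta^2/2$. Define $y_0<\beta$ by $J(y_0)=\ln2-\eta^2$. Since $J(y)\le\rho y^2/2$ and $\rho(1+y_0)e^{-y_0}\ge\eta^2/2$, we have $\rho^{-1/2}\le y_0\le k$. Put
$$m_0=y_0/\beta,\qquad E_0=\rho e^{-y_0},\qquad E_1=E_0+4\rho\eta.$$
Then
$$A(y_0)+y_0E_0=\eta^2,\qquad A(y_0)+y_0E_1\le\varepsilon^3.\tag{3.1}$$
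Let $S=\{H\le E_1n\}$ and $S^\pm=\{H\le E_1n\pm\sqrt n\}$.

**Lemma 3.1.** The following hold w.e.h.p.

(i) Every $\sigma\in S^+$ has $|\sum_v\sigma_v|\le\varepsilon n$. If two elements of $S^+$ are at distance $un$, then $u\le\varepsilon$, or $u\ge1-\varepsilon$, or $|1-2u|\le\varepsilon$.

(ii) For all $y\ge y_0$, $\ \sum_{\sigma\notin S^-}e^{-y(H(\sigma)-\min H)}\le e^{-\eta^2n/2}$.

*Proof.* (i) By Lemma 2.1 and (3.1), $\mathbb P(\sigma\in S^+)\le2^{-n}e^{\varepsilon^3n+o(n)}$. At most $2^{n+1}e^{-\varepsilon^2n/2}$ colorings violate the balance condition, which gives the first claim.

The expected number of pairs in $S^+$ at distance $un$ has rate at most $\ln2+\mathcal H(u)+2tE_1-L_t(u)$. By (2.4), the choices $t=y_0/2$ and $t=y_0$ bound this by
$$\varepsilon^3+\mathcal H(u)-\tfrac13(1-\omega(u))\qquad\text{and}\qquad2\varepsilon^3+\mathcal H(u)-\ln2+2\omega(u).$$
By (2.2) and (2.3), one of these is negative, uniformly over the excluded $u$.

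(ii) It suffices to take $y=y_0$. By Lemma 2.2, $\Phi=\Phi_{\rm ann}$ near $y_0$. By convexity, the mean Gibbs energy per vertex at $y_0$ tends to $-\Phi_{\rm ann}'(y_0)\le E_0+2\rho q$. So $\min H\le(E_0+3\rho q)n$ w.e.h.p.

The expectation of $\sum_{\sigma\notin S^-}e^{-y_0H(\sigma)}$ has rate at most
$$A(y_0-\eta)-\eta E_1\le A(y_0)-3\rho\eta^2\le-y_0E_0-\eta^2.$$
Apply Markov's inequality. ∎

On this event, being at distance at most $\varepsilon n$ is an equivalence relation on $S$. Its classes are the *clusters*. Distinct clusters are more than $n/4$ apart. Write $Z_y(B)=\sum_{\sigma\in B}e^{-yH(\sigma)}$. Let $\mu_\gamma$ be the Gibbs measure at $\beta$ conditioned on the cluster $\gamma$.

For every hypergraph define
$$Y_m=\min\sum_BZ_\beta(B)^m,$$
where the minimum is over partitions of the cube into sets $B$ of diameter at most $n/4$. Adding an edge changes $\ln Y_m$ by at most $\beta$, so $\ln Y_m$ is concentrated. On the event of Lemma 3.1,
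$$Y_m=(1+o(1))\sum_\gamma Z_\beta(\gamma)^m\qquad(m_0\le m\le1).\tag{3.2}$$
For the upper bound, partition into clusters and singletons. For the lower bound, note that each part meets at most one cluster and that $t\mapsto t^m$ is subadditive.

Put $\Phi_m=\limsup_n(mn)^{-1}\mathbb E\ln Y_m$. Then $\Phi_1=\Phi(\beta)$. The function $\Phi_m$ is continuous in $m$, because $|\ln Z_\beta(B)|\le n+\beta\cdot\#\text{edges}$.

**Lemma 3.2.** $\Phi_{m_0}>\Phi(\beta)$.

*Proof.* We have $Z_{y_0}(\gamma)\le Z_\beta(\gamma)^{m_0/2}Z_{y_0/2}(\gamma)$. By Cauchy–Schwarz,
$$Z_{y_0}(S)^2\le\sum_\gamma Z_\beta(\gamma)^{m_0}\cdot\sum_\gamma Z_{y_0/2}(\gamma)^2 .$$
W.h.p. the left side has rate $2A(y_0)-O(\rho q)$, by Lemmas 2.2 and 3.1. The last sum involves only pairs with $u\le\varepsilon$. By (2.4) and (2.2), its rate is w.h.p. at most $A(y_0)+e^{-k/6}$. Hence
$$\Phi_{m_0}/\beta\ge\bigl(A(y_0)-2e^{-k/6}\bigr)/y_0 .$$

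Let $y_1=y_0+\eta^3$. Since $J'\le\rho$, we have $J(y_1)\le\ln2-\eta^2/2$, so $y_1<\beta$. Using $Z_\beta^{1/\beta}\le Z_{y_1}^{1/y_1}$ and $(A/y)'=-(\ln2-J)/y^2$,
$$\Phi(\beta)/\beta\le A(y_1)/y_1\le A(y_0)/y_0-\eta^5/(2(k+1)^2).$$
The last term exceeds $2e^{-k/6}/y_0$ in absolute value. ∎

The next lemma says that most vertices keep their color in a cluster, even after conditioning on distant vertices.

**Lemma 3.3.** Fix $m\in[m_0,1]$ and let $r_0=(\varepsilon e^{-m\beta})^{1/m}$. There are numbers $\Gamma(v,w)\ge0$, depending only on the hypergraph, with $\mathbb E\sum_{v,w}\Gamma(v,w)=O(n)$, such that the following holds w.h.p. For every cluster $\gamma$ and $\sigma\in\gamma$, at least $(1-2\varepsilon)n$ vertices $v$ satisfy
$$\mu_\gamma(\tau_v\ne\sigma_v,\ \mathcal A)\le r_0\,\mu_\gamma(\mathcal A)+\sum_{w\in I}\Gamma(v,w)$$
for every vertex set $I\not\ni v$ and every event $\mathcal A$ determined by $\tau|_I$.

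*Proof.* **A potential.** Let $b_0=1-e^{-y_0}$ and $K=0.9\lambda b_0$. Given $\sigma$, a vertex set $U$ and an edge $a$, put $c_a(U)=-1$ if $a\cap U=\{v\}$ and all other vertices of $a$ have color $-\sigma_v$. Otherwise put $c_a(U)=|a\cap U|$ if $\sigma$ is constant on $a\setminus U$, and $c_a(U)=0$ if it is not. Let
$$\Psi(U)=K|U|+\sum_ac_a(U).$$

We claim that w.h.p. $\Psi(U)<0$ whenever $\sigma\in S$ and $\varepsilon n\le|U|\le2\varepsilon n$. Fix $U$, and fix $\sigma$ with $|\sum\sigma_v|\le\varepsilon n$. For each $v\in U$ and each color, the mean number of edges at $v$ whose other vertices lie outside $U$ and have that color is $\lambda(1+O(k\varepsilon))$. Put $t=b_0/100$. The Poisson exponential formula, applied to $-y_0H(\sigma)+t\Psi(U)$, and (3.1) give
$$\mathbb P(\sigma\in S,\ \Psi(U)\ge0)\le2^{-n}e^{\varepsilon^3n+o(n)}\exp\Bigl(|U|\bigl[tK-\lambda(1-e^{-t})+\lambda(1-b_0)(e^t-1)+O(\lambda k\varepsilon)\bigr]\Bigr).$$
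The error term includes the edges with $j\ge2$ vertices in $U$. Their contribution to the exponent is at most $\frac{dn}k\sum_{j\ge2}\binom kj(2e\varepsilon)^j\,2(\frac{1+\varepsilon}2)^{k-j}$.

By (2.1), $\lambda b_0^2\ge k/3$. So the bracket is at most $-0.1\lambda b_0t+1.5\lambda t^2+O(1)\le-k/4000$. There are at most $(e/\varepsilon)^{|U|}$ sets of each size, and a union bound proves the claim.

**A Peierls argument.** Fix $\sigma\in\gamma$ and let $U$ maximize $\Psi$ among sets of size at most $2\varepsilon n$. Since $\Psi(\emptyset)=0$, we have $|U|<\varepsilon n$.

Let $\tau\in\gamma$ and $v\notin U$ with $\tau_v\ne\sigma_v$. Call two vertices adjacent if they share an edge. Let $T$ be the component of $v$ in $\{w\notin U:\tau_w\ne\sigma_w\}$, and obtain $\tau'$ from $\tau$ by flipping $T$. For each edge $a$ meeting $T$ we have $\tau'=\sigma$ on $a\setminus U$, and
$$\mathbf 1\{a\text{ monochromatic in }\tau'\}-\mathbf 1\{a\text{ monochromatic in }\tau\}\le c_a(U\cup T)-c_a(U).$$
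To check this, consider three cases.

* If $c_a(U\cup T)=-1$, both sides equal $-1$.
* If not, and $\sigma$ is constant on $a\setminus U$, the right side is at least $1$.
* In the remaining case the left side is at most $0$ and $c_a(U)=0$.

Since $|U\cup T|\le2\varepsilon n$, maximality of $U$ gives $H(\tau')\le H(\tau)-K|T|$. In particular $\tau'\in\gamma$.

Let $\zeta=e^{-\beta K}$. Summing over connected sets $T$, put $P_v(\zeta)=\sum_{T\ni v}\zeta^{|T|}$ and $\Gamma(v,w)=\sum_{T\ni v,w}\zeta^{|T|}$. For fixed $T$ the flip is injective, and it preserves $\mathcal A$ unless $T$ meets $I$. This proves the stated inequality for $v\notin U$, with $P_v(\zeta)$ in place of $r_0$.

**Counting connected sets.** We have $K\ge0.6k$, and $y_0K\ge1.24k$ by (2.1). Hence $\zeta\le\zeta^m\le e^{-m\beta-1.2k}$.

A connected set is spanned by a rooted tree of distinct edges, each of which introduces a nonempty set of new vertices. Counting these trees bounds $\mathbb EP_v(z)$ by the least solution of $g=z\exp\bigl((d+o(1))((1+g)^{k-1}-1)\bigr)$. Thus $\mathbb EP_v(z)\le2z$ for $z\le1/(10dk)$, which includes $z=2\zeta$. In particular $\mathbb E\sum_w\Gamma(v,w)\le\mathbb EP_v(2\zeta)\le4\zeta$.

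Moreover $\frac1n\sum_vP_v(\zeta)\le4\zeta$ w.h.p. Indeed, for fixed $s$ the terms with $|T|\le s$ obey the law of large numbers for local subgraph counts, and the others have mean at most $2^{-s}\cdot4\zeta$. So all but $\varepsilon n$ vertices have $P_v(\zeta)\le4\zeta/\varepsilon\le r_0$. ∎

## 4. Contraction of the cavity equations

In this section $y=m\beta$, and we assume only $J(y)\ge2/3$. All estimates are uniform in $m$ and $\beta$.

### 4.1 Distances

Give $[0,1]$ the metric $\mathsf d(x,x')=\sum_s|x(s)^m-x'(s)^m|$, and write $|I|$ for the $\mathsf d$-diameter of an interval. Let $\mathcal W$ be the corresponding $L^1$ Wasserstein distance between surveys. Let $\mathcal W_2$ be the $L^2$ Wasserstein distance, built on $\mathcal W$, between laws of surveys.

Call $x$ *$s$-rigid* if $x(-s)^m\le\varepsilon e^{-y}$, that is, if $x(-s)\le r_0$. An interval is $s$-rigid if all its points are. *Rigid* means $s$-rigid for some $s$. A law $\pi$ is *good* if it is supported on symmetric surveys and $\mathbb E_\pi Q(\text{not rigid})\le\varepsilon$. The good laws form a closed set containing $\pi_0$.

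For each $j$,
$$1-f_s\le\prod_lx_l(s)^m,\qquad f_s\ge\max\{e^{-y},x_j(-s)^m\},\qquad0\le\frac{\partial f_s}{\partial\,(x_j(-s)^m)}\le\prod_{l\ne j}x_l(s)^m.\tag{4.1}$$
For the last bound, write $f_s=(1-P+Pw)^m$ with $w=x_j(-s)$ and $P=b\prod_{l\ne j}x_l(s)$, and use $1-P+Pw\ge w$.

For a 1-Lipschitz function $\phi$ on $([0,1],\mathsf d)$ with $|\phi|\le2$, define its *nonlinear part*
$$\phi^\circ(F)=\|F\|\phi(x(F))-\phi(1)F_+-\phi(0)F_- .$$

**Lemma 4.1.** We have $|\phi^\circ(F)|\le C\min(F_+,F_-)$. Suppose $F,F'$ lie in a box $\prod_s[\underline F_s,\overline F_s]\subset(0,\infty)^2$, and put
$$R=\sum_s(\overline F_s-\underline F_s)\min\{1,\overline F_{-s}/\underline F_s\}.$$
Then $|\phi^\circ(F)-\phi^\circ(F')|\le CR$ and $\|\overline F\|\,\mathsf d(x(F),x(F'))\le CR$.

*Proof.* Since $x(F)(s)^m=F_s/\|F\|$ and $\|F\|\le|F|_1\le2\|F\|$, the triangle inequality gives $\|F\|\,\mathsf d(x(F),x(F'))\le3|F-F'|_1$. So $\phi^\circ$ is $C$-Lipschitz. It is 1-homogeneous and vanishes on the axes, which gives the first claim.

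Suppose $F'$ arises from $F$ by multiplying coordinate $s$ by $1+\delta$, with $\delta\ge0$. Then $|F'-F|_1=\delta F_s$ and $|F'-(1+\delta)F|_1=\delta F_{-s}$. Using the better of these two comparisons, both $|\phi^\circ(F')-\phi^\circ(F)|$ and $\|F'\|\,\mathsf d(x(F'),x(F))$ are at most $C\delta\min(F_+,F_-)\le CR$.

For the bound on $\phi^\circ$, change one coordinate at a time. For the last bound, note that the extreme values of $x$ on the box occur at the two corners adjacent to $\overline F$. ∎

### 4.2 Limit structures

The next fact is standard; compare [A].

**Lemma 4.2.** Let $P$ be a random probability measure on $\mathcal X^{\mathbb N}$, with $\mathcal X$ compact metric, whose law is invariant under finite permutations. Almost surely, under $P$, the conditional law of each coordinate given all the others is tail measurable. In particular the coordinates are independent given the tail σ-field.

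*Proof.* Let $f$ be bounded. By exchangeability and martingale convergence, the averaged $L^2$ norm of $P(f(X_i)\mid X_j,\,j\in I)$ is the same for all infinite sets $I\not\ni i$. So conditioning on $\{j\ne i\}$ and on $\{j>N\}$ gives the same result when $N\ge i$. Let $N\to\infty$. ∎

A *structure* is a random probability measure $\nu$ on the space of probability measures $\mu$ on $\{\pm\}^{\mathbb N}$, invariant in law under finite permutations of the sites. One should think of $\mu$ as a cluster and of $\nu$ as the distribution of clusters.

Let $I_i=I_i(\mu)$ be the smallest closed interval containing the essential range of $\mu(\sigma_i=+\mid\sigma_j,\,j\ne i)$. Let $x_i$ be its midpoint. Let $\xi$ be the tail σ-field of $(I_i)$ under $\nu$. Define
$$Q_i=\text{law of }x_i\text{ under }\nu(\cdot\mid\xi),\qquad w_i=\nu(|I_i|\mid\xi).$$
Lemma 4.2 applies twice. Under $\mu$, the spins are independent given their tail, with marginals in the intervals $I_i$. Under $\nu$, the intervals are independent given $\xi$.

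The structure is *admissible* if almost surely
$$\lim_N\frac1N\#\{i\le N:I_i\text{ is not rigid}\}\le2\varepsilon,\qquad\lim_N\frac1N\sum_{i\le N}\Bigl(\int(2x-1)\,dQ_i\Bigr)^2\le17\varepsilon.\tag{4.2}$$

A *marking* is an i.i.d. sequence of surveys $Q_i^*$ with a good law, jointly exchangeable with $\nu$. Put
$$t_i=\mathcal W(Q_i,Q_i^*),\qquad\Delta=\mathbb E\bigl[t_1^2+e^{k/4}w_1^2\bigr],$$
where $\mathbb E$ includes the sampling of $\mu$ from $\nu$.

The *extension* $\nu'$ adds a site $0$ as follows. Take an independent $D\sim$ Poisson$(d)$, and label the first $(k-1)D$ sites by pairs $aj$. Put
$$\psi(s,\sigma)=\prod_{a\le D}\bigl(1-b\mathbf 1\{\sigma_{aj}=s\text{ for all }j\}\bigr),\qquad W(\mu)=\Bigl(\sum_s\int\psi(s,\sigma)\,d\mu\Bigr)^m.$$
Let $\mu'$ be the law of $s$ and the unlabelled spins under the measure proportional to $\psi(s,\sigma)\mu(d\sigma)$. Let $\nu'$ be the law of $\mu'$ under $W\,d\nu/\nu(W)$. Give site $0$ the mark $Q_0^*=\mathsf T((Q_{aj}^*))$. Write $\mathbb E'$ for expectation in the extension, and put $\Delta'=\mathbb E'[t_0^2+e^{k/4}w_0^2]$.

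**Proposition 4.3.** For an admissible marked structure, $Q_0^*$ has a good law. If in addition $\nu'$ is exchangeable, or all $Q_i$ are symmetric, then $\Delta'\le\Delta/2$.

*Proof.* Conditional independence of the spins and positivity of $\psi$ show that the intervals of unlabelled sites are unchanged by the extension. Hence $\xi$ is unchanged too.

**Step 1: one site.** Draw two independent samples from $\nu$. Quantities belonging to the second carry a tilde. For each site take its mark and the two conditional laws of $I_i$ given $\xi$. These triples form an exchangeable sequence, so they are i.i.d. given their de Finetti σ-field $\mathcal G$. Write $\mathbb E_{\mathcal G}$ and $\|\cdot\|_2$ for the conditional mean and $L^2$ norm.

Let $\langle\cdot\rangle$ average over $\mu\sim\nu(\cdot\mid\xi)$ and over points $x_i^*\sim Q_i^*$. Here $x_i^*$ is optimally coupled to $x_i$, independently over $i$. Let $\hat I_i$ be the convex hull of $I_i\cup\{x_i^*\}$, and put
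$$u_i=\langle|\hat I_i|\rangle\le t_i+w_i,\qquad u=\|u_1\|_2,\qquad w=\|w_1\|_2,\qquad X_{is}=\max_{x\in\hat I_i}x(s)^m .$$

A rigid point is within $2\varepsilon$ of $0$ or $1$. So every survey satisfies
$$\mathcal W(Q,Q^\circ)\le C\Bigl(\varepsilon+Q(\text{not rigid})+\Bigl|\int(2x-1)\,dQ\Bigr|\Bigr).$$
From (4.2) and goodness of the marks we obtain
$$u\le C\sqrt\varepsilon,\qquad\|\langle X_{1s}\rangle\|_2\le\tfrac12+C\sqrt\varepsilon,\qquad\mathbb E_{\mathcal G}\langle\mathbf 1\{\hat I_1\text{ is }s\text{-rigid}\}\rangle=\tfrac12+O(\sqrt\varepsilon).\tag{4.3}$$
The last estimate uses that $|\hat I_1|\ge1$ when $I_1$ and $x_1^*$ are rigid with opposite signs.

**Step 2: one edge.** Let $\underline f_s,\overline f_s$ be the minimum and maximum of $f_s$ on $\prod_{j<k}\hat I_j$. With $\theta=\min(1/2,1/y)$, define
$$\underline g_s=\langle\underline f_s\rangle,\quad\overline g_s=\langle\overline f_s\rangle,\quad g_s=\langle f_s((x_j))\rangle,\quad g^*=\langle f_\pm((x_j^*))\rangle,\quad h_s=\bigl\langle\overline f_s\,(\overline f_{-s}/\underline f_s)^\theta\bigr\rangle .$$
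The value $g^*$ does not depend on the sign, because the marks are symmetric. Put $\delta=\sum_s(\overline g_s-\underline g_s)$, and define $\delta^0$ in the same way using $I_j$ in place of $\hat I_j$. By (4.1), (4.3) and independence,
$$\|\delta\|_2\le Ckqu,\qquad\|\delta^0\|_2\le Ckqw.\tag{4.4}$$

Let $g$ be any of $\underline g_s,\overline g_s,g_s,g^*$. We claim that $1/4\le h_s\le e$ and
$$\begin{gathered}\|1-g\|_2+\|1-h_s\|_2\le Cq,\\ d\,\mathbb E_{\mathcal G}(1-g)=\lambda(1-e^{-y})+O(1),\qquad d\,\mathbb E_{\mathcal G}(1-h_s)\ge\lambda(1-e^{-y})+k/4 .\end{gathered}\tag{4.5}$$

By (4.1), $\underline f_s^{-\theta}\le e$ and $h_s\ge\langle x_1^*(+)x_2^*(-)\rangle=1/4$. Each integrand above differs from $1$ by at most $C\sum_s\prod_jX_{js}$, which gives the $L^2$ bounds.

For the means, let $\mathcal A_s$ be the event that all $k-1$ hulls are $s$-rigid. It has probability $q(1+O(k\sqrt\varepsilon))$. On $\mathcal A_s$ we have $f_s=e^{-y}(1+O(k\varepsilon))$, $f_{-s}\ge1-\varepsilon$ and $\prod_jX_{js}\ge1-k\varepsilon$. Consequently, by (4.3), $\prod_jX_{js}$ has integral $O(qk\sqrt\varepsilon)$ off $\mathcal A_s$. Since $\lambda k\sqrt\varepsilon\le1$, this gives the mean of $g$, and also
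$$d\,\mathbb E_{\mathcal G}(1-h_s)=\lambda(1-e^{-y})+\lambda(1-e^{-\theta y})(1-e^{-(1-\theta)y})+O(1).$$
If $y\le2$, the middle term is at least $k/3$ by (2.1). If $y\ge2$, it is at least $\frac23k(1-e^{-1})^2>0.26k$. This proves (4.5).

Call the edge *bad* if $\min_s\underline g_s<1/4$. By (4.1), $\underline g_s\ge\langle x_j^*(-s)^m\rangle-u_j\ge\frac12-u_j$ for every $j$. Hence
$$\mathbb P_{\mathcal G}(\text{bad})\le(16u^2)^{k-1}\le q^3u^2.\tag{4.6}$$
From now on replace each $g$ by $\max(g,1/4)$, leaving $\delta$ and $\delta^0$ as they are. This changes nothing on edges that are not bad, never changes $g^*\ge1/2$, and preserves (4.5).

**Step 3: products over the new edges.** Let $V$ be a product of at most ten factors of the forms $g^{\pm1}$, $\tilde g^{\pm1}$ and $h_s$, with exponents summing to zero. Suppose $i$ of the factors have the form $h_s$. Expanding around $1$, and using (4.5) and $dq^2\le1$, gives
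$$V\le C,\qquad\|V-1\|_2\le Cq,\qquad\mathbb E_{\mathcal G}\prod_{a\le D}V_a=e^{d\,\mathbb E_{\mathcal G}(V-1)}\le Ce^{-ik/4}.\tag{4.7}$$
For an edge variable $X$ and a $\mathcal G$-measurable number $c$, tilting the Poisson process gives
$$\mathbb E_{\mathcal G}\Bigl[\Bigl(\sum_aX_a-dc\Bigr)^2\prod_aV_a\Bigr]=e^{d\,\mathbb E_{\mathcal G}(V-1)}\Bigl(d\,\mathbb E_{\mathcal G}[VX^2]+d^2\bigl(\mathbb E_{\mathcal G}[VX]-c\bigr)^2\Bigr).\tag{4.8}$$
For $c=0$ this is at most $Ce^{-ik/4}d^2\|X\|_2^2$.

Define
$$\Pi_s=\prod_ag_{as},\quad\Pi^*=\prod_ag_a^*,\quad\underline\Pi=\prod_a\underline g_{a+},\quad\overline\Pi=\sum_s\prod_a\overline g_{as},\quad\Pi^h=\sum_s\prod_ah_{as}.$$
Let $\bar Q=\mathbb E_{\mathcal G}Q_1$. This is also the limiting empirical distribution of the $x_i$, so it is $\xi$-measurable. Put
$$\kappa=\int(f_+-f_-)\,d\bar Q^{\otimes(k-1)},\qquad\vartheta=\ln(g_+/g_-).$$

Let $\mathcal B$ be the event that some new edge is bad. Define $\mathcal E_1,\mathcal E_2,\mathcal E_3$ to equal $1$ on $\mathcal B$. Off $\mathcal B$, let them be the minimum of $1$ and, respectively,
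$$\frac{\Pi^h\,\overline\Pi}{\underline\Pi^2}\sum_a\delta_a,\qquad\frac{\overline\Pi}{\underline\Pi}\sum_a\delta_a^0,\qquad\Bigl|\sum_a\vartheta_a-d\kappa\Bigr|.$$
We claim
$$\mathbb E'(\mathcal E_1^2+\mathcal E_3^2)\le Ck^2\lambda^2e^{-k/2}\Delta,\qquad\mathbb E'\mathcal E_2^2\le Ck^2\lambda^2e^{-k/4}\Delta.\tag{4.9}$$

First we control the change of measure. We have $W=\|F^\mu\|$, where $F_s^\mu=(\int\psi(s,\cdot)\,d\mu)^m$. Conditioning on the tail of the spins shows that $F^\mu$ lies in the smallest box $\mathcal R^0$ containing all values of $F$ on $\prod I_{aj}$. Hence $z=\langle W\rangle$ satisfies $z\le\overline\Pi$, and $z\ge\underline\Pi$ off $\mathcal B$.

On $\xi$, the density of $\nu'$ with respect to $\nu$ is $z/\nu(z)$. If $\nu(\mathcal B)\le1/2$, then $1/\nu(z)\le4\nu(1/\underline\Pi)$ by Cauchy–Schwarz. Therefore
$$\mathbb E'\mathcal E_j^2\le2\mathbb P(\mathcal B)+4\,\mathbb E\bigl[\mathcal E_j^2\;\overline\Pi/\tilde{\underline\Pi}\bigr].$$

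Expand $\overline\Pi$ and $\Pi^h$ and apply (4.8). The terms involving $\mathcal B$ contribute at most $C\lambda^2q\,\mathbb Eu^2$, by (4.6) and the choice $X=\mathbf 1_{\rm bad}$. For $\mathcal E_1$ take $X=\delta$ and $i=2$. For $\mathcal E_2$ take $X=\delta^0$ and $i=0$.

For $\mathcal E_3$ take $X=\vartheta$ and $c=\kappa$. Since $|g_+-g_-|\le\delta$, we have $|\vartheta|\le4\delta$ and $|\vartheta-(g_+-g_-)|\le C\delta(2-g_+-g_-)$. Also $|\mathbb E_{\mathcal G}(g_+-g_-)-\kappa|\le q^3u^2$ by (4.6). By Cauchy–Schwarz, $|\mathbb E_{\mathcal G}[V\vartheta]-\kappa|\le Ckq^2u$. So (4.8) is at most $Ck^2\lambda^2qu^2$.

Finally, $q\le e^{-k/2}$, $\mathbb Eu^2\le2\Delta$ and $\mathbb Ew^2\le e^{-k/4}\Delta$. Together with (4.4), this proves (4.9).

**Step 4: the new site.** Work off $\mathcal B$. Let $\mathcal R\supset\mathcal R^0$ be the box with sides $[\prod_a\underline f_{as},\prod_a\overline f_{as}]$, and let $R$ be as in Lemma 4.1. Let $F,F^*\in\mathcal R$ be computed from $(x_{aj})$ and $(x_{aj}^*)$. Let $B^0$ be the $\langle\cdot\rangle$-mean of the sum of the two side lengths of $\mathcal R^0$.

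Telescope the products, and use $\min(1,t)\le t^\theta$ and $\underline f_s^{-\theta}\le e$. This gives
$$\langle R\rangle\le C\Pi^h\sum_a\delta_a,\qquad B^0\le C\,\overline\Pi\sum_a\delta_a^0,\qquad|\Pi_s-\Pi^*|\le C\,\overline\Pi\sum_a\delta_a,\qquad\langle\min_sF_s^*\rangle\le\Pi^h.\tag{4.10}$$

Bayes' formula shows $I_0\subset x(\mathcal R^0)$. By Lemma 4.1, $zw_0=\langle W|I_0|\rangle\le C\langle R\rangle$, so
$$w_0\le C\mathcal E_1.\tag{4.11}$$

Now let $\phi$ be 1-Lipschitz with $Q_0^*(\phi)=0$. Then $|\phi|\le2$. Applying Lemma 4.1 first to $\mathcal R^0$ and then to $\mathcal R$,
$$\begin{aligned}zQ_0(\phi)=\langle W\phi(x_0)\rangle&=\langle\|F\|\phi(x(F))\rangle+O(B^0)\\&=\phi(1)\Pi_++\phi(0)\Pi_-+\langle\phi^\circ(F^*)\rangle+O(B^0+\langle R\rangle).\end{aligned}$$
The condition $Q_0^*(\phi)=0$ says that $\langle\phi^\circ(F^*)\rangle=-(\phi(1)+\phi(0))\Pi^*$. In particular $|\phi(1)+\phi(0)|\le C\Pi^h/\Pi^*$. Substituting and using (4.10),
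$$Q_0(\phi)=(\phi(1)-\phi(0))\frac{\Pi_+-\Pi_-}{2z}+O\Bigl(\frac{\Pi^h\,\overline\Pi}{\underline\Pi^2}\sum_a\delta_a+\frac{\overline\Pi}{\underline\Pi}\sum_a\delta_a^0\Bigr).$$

We have $\Pi_+-\Pi_-=(\Pi_++\Pi_-)\tanh(\frac12\sum_a\vartheta_a)$ and $\Pi_++\Pi_-\le2z+2B^0$. Put $\chi=\min\{1,(\Pi_++\Pi_-)/2z\}$ and $\mathcal E=\mathcal E_1+\mathcal E_2+\mathcal E_3$. Then
$$Q_0(\phi)=\chi\,(\phi(1)-\phi(0))\tanh(d\kappa/2)+O(\mathcal E).\tag{4.12}$$
Both (4.11) and (4.12) are trivial when the relevant error equals $1$, so they also hold on $\mathcal B$.

**Step 5: the mean bias.** If all $Q_i$ are symmetric, then $\kappa=0$. Suppose instead that $\nu'$ is exchangeable. We use the fact that an excess of one color pushes the new site towards the other color.

Let $\check Q$ be the reflection of $\bar Q$ under $x\mapsto1-x$. Put
$$\varphi_0(x)=\sum_{l=0}^{k-2}\int f_+(x,\cdot)\,d\bar Q^{\otimes l}\,d\check Q^{\otimes(k-2-l)},\qquad\varphi(x)=\varphi_0(x)-\varphi_0(1-x).$$
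Telescoping gives $\bar Q(\varphi)=\kappa$. The function $\varphi$ is nonincreasing, and it is $Ckq$-Lipschitz by (4.1) and (4.3). Also $Q_0^*(\varphi)=0$, because $Q_0^*$ is symmetric.

Under $\mathbb E'$, de Finetti's theorem says that $x_0$ has law $\bar Q$ given $\bar Q$. By (4.12),
$$\mathbb E'\kappa^2=\mathbb E'[\kappa\,Q_0(\varphi)]\le Ckq\,\mathbb E'[|\kappa|\mathcal E],$$
because $\kappa(\varphi(1)-\varphi(0))\tanh(d\kappa/2)\le0$. Hence $\mathbb E'(d\kappa)^2\le Ck^2\lambda^2\,\mathbb E'\mathcal E^2$.

**Step 6: conclusion.** Kantorovich duality and (4.12) give $t_0\le C(d|\kappa|+\mathcal E)$. Together with Step 5, (4.9) and (4.11), this yields
$$\Delta'\le Ck^4\lambda^4e^{-k/4}\Delta\le\Delta/2 .$$

It remains to prove goodness. The survey $Q_0^*$ is symmetric. If $x(F^*)$ is not rigid, both coordinates of $F^*$ exceed $\varepsilon e^{-y}\|F^*\|$. Then $\|F^*\|\le C\varepsilon^{-1}\sum_s(F_s^*)^{1-\theta}(F_{-s}^*)^\theta$. So $Q_0^*(\text{not rigid})\le C\varepsilon^{-1}\Pi^h/\Pi^*$. By (4.7), its mean is at most $C\varepsilon^{-1}e^{-k/4}\le\varepsilon$. ∎

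## 5. Proof of Theorem 1

**Part (a).** Let $\pi,\pi'$ be good laws, and let $(Q_i,Q_i^*)$ be i.i.d. copies of an optimal coupling. Let $\nu$ be the law of the product measure whose marginals $x_i\sim Q_i$ are drawn independently. This structure is admissible, has $w_i=0$, and has $Q_0=\mathsf T((Q_{aj}))$. By Proposition 4.3, $\mathsf T$ preserves goodness and
$$\mathcal W_2(\mathsf T\pi,\mathsf T\pi')\le2^{-1/2}\mathcal W_2(\pi,\pi').\tag{5.1}$$
So $\mathsf T$ has a unique good fixed point $\pi_*$, and $\mathcal W_2(\pi_\ell,\pi_*)\le2^{1-\ell/2}$.

**Part (b).** By Lemmas 2.2 and 2.3, we may assume $J(\beta)>\ln2-\eta^2/2$ and need only the lower bound. Here $G_n$ is the Poisson model with $p=d/\binom{n-1}{k-1}$. Fix $m\in[m_0,1]$ and put $\Lambda_n=\mathbb E\ln Y_m(G_n)$.

**Proposition 5.1.** Let $\zeta>\Phi(\beta)$. Along any sequence $n\to\infty$ with $\Lambda_n\ge m\zeta n$, we have $\Lambda_{n+1}-\Lambda_n\to\mathcal F(m,m\beta)$.

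*Proof.* **Construction.** Let $G^j$ be $G_{n+1}$ with its last $j$ vertices removed. For each fixed $j$, Section 3 applies to $G^j$.

Sample i.i.d. uniform vertices $v_1,v_2,\dots$ of $G^j$. Choose a cluster $\gamma$ with probability proportional to $Z_\beta(\gamma)^m$, and record the law of $(\tau_{v_i})_i$ under $\mu_\gamma$. This defines a structure $\nu_n^j$.

For each $\ell$, attach to site $i$ the survey $Q_i^{(\ell)}$ obtained by running $\mathsf T$ on the depth-$\ell$ neighborhood of $v_i$, starting from $Q^\circ$ at depth $\ell$. If that neighborhood is not a hypertree, use $Q^\circ$.

By compactness, pass to a subsequence along which these objects converge in law for every $j$. Call the limits $\nu^j$. By local convergence of the hypergraph, the limiting marks $Q_i^{(\ell)}$ are i.i.d. with law $\pi_\ell$.

**The cavity relation.** The cutoff $S$ can be replaced by any set between $S^-$ and $S^+$ without changing the limits or (3.2). To see this, suppose a class has weight $\alpha+\alpha'$, where $\alpha'$ comes from outside $S^-$. Deleting that part changes its $m$-th power by at most $\alpha'^m$. It changes its measure by $\alpha'/(\alpha+\alpha')$ in total variation, and $(\alpha+\alpha')^{m-1}\alpha'\le\alpha'^m$. By Lemma 3.1(ii), these errors sum to $o(Y_m)$.

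For $G^j$, use the cutoff $S(G^{j+1})\times\{\pm\}$. This is allowed when the last vertex has degree at most $\sqrt n/2$. The classes are then $\gamma\times\{\pm\}$, and their $m$-th power weights are $Z_\beta(\gamma)^mW(\mu_\gamma)$. The last vertex has asymptotically Poisson$(d)$ edges with uniform neighbors, and by symmetry it may serve as the first sampled site. For fixed $D$, the extension map is continuous.

It follows that $\nu^j$, with the depth-$(\ell+1)$ mark of its first site, has the law of the extension of $\nu^{j+1}$ with depth-$\ell$ marks. In particular that extension is exchangeable. We also get $Y_m(G^j)/Y_m(G^{j+1})=(1+o(1))\nu_n^{j+1}(W)$.

Similarly, $G_n$ is obtained from $G^1$ by adding Poisson$(d(k-1)/k)$ uniform edges. Let $W_e(\mu)$ be the $m$-th power of the $\mu$-average of their joint Boltzmann factor. Then
$$\Lambda_{n+1}-\Lambda_n\to\mathbb E\ln\nu^1(W)-\mathbb E\ln\nu^1(W_e).\tag{5.2}$$
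Expectations converge because the exceptional events have superpolynomially small probability, and off them the increments are at most linear in the number of added edges.

**Admissibility.** Fix $N\le N'$ and $\delta>0$. For $i\le N$ consider the following closed condition on $\mu$: for some sign $s$, we have $\mu(\sigma_i=-s,\mathcal A)\le r_0\mu(\mathcal A)+\delta$ for all events $\mathcal A$ determined by the other spins among the first $N'$.

By Lemma 3.3, the number of $i\le N$ for which it fails is dominated by Bin$(N,2\varepsilon)$, up to an event of probability $o(1)$. This passes to the limit. Let $\delta\to0$, then $N'\to\infty$, then $N\to\infty$. We obtain the first condition in (4.2).

For the second condition we use the hypothesis. By concentration and the ratio estimates above, w.h.p.
$$Y_m(G^j)\ge e^{m\zeta n-o(n)},\qquad\max_\gamma Z_\beta(\gamma)^m\le e^{m\Phi(\beta)n+o(n)}.$$
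So two independently sampled clusters are w.h.p. neither equal nor opposite. By Lemma 3.1(i), colorings drawn from them have normalized overlap in $[-\varepsilon,\varepsilon]$.

In the limit, let $\mu,\tilde\mu$ be independent samples from $\nu=\nu^j$, with $\sigma\sim\mu$ and $\tilde\sigma\sim\tilde\mu$. Then the Cesàro mean of $\sigma_i\tilde\sigma_i$ is at most $\varepsilon$ almost surely. Rigidity bounds the Cesàro mean of $|\sigma_i-(2x_i-1)|$ by $8\varepsilon$. Hence the Cesàro mean of $(2x_i-1)(2\tilde x_i-1)$ is at most $17\varepsilon$.

Let $\mathcal C_L$ be the finite σ-field generated by the endpoints of $I_1,\dots,I_L$, rounded down to multiples of $2^{-L}$. Conditioning both samples on the same atom shows that the Cesàro mean of $\nu(2x_i-1\mid\mathcal C_L)^2$ is at most $17\varepsilon$. The quantity $\mathbb E(\nu(x_i\mid\mathcal C_L)-\nu(x_i\mid\xi))^2$ is the same for all $i>L$. It tends to $0$ as $L\to\infty$, by exchangeability, martingale convergence and Lemma 4.2. This gives the second condition in (4.2).

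**Conclusion.** Let $\Delta(j,\ell)$ be the value of $\Delta$ for $\nu^j$ with depth-$\ell$ marks. Proposition 4.3 gives $\Delta(j,\ell+1)\le\Delta(j+1,\ell)/2$. Since $\Delta$ is bounded, $\Delta(1,\ell)\to0$.

Thus $w_i=0$ in $\nu^1$, so $\mu$ is a product measure with marginals $x_i$. Given $\xi$, these marginals are independent with laws $Q_i$, and $\mathbb E\,\mathcal W(Q_i,Q_i^{(\ell)})^2\to0$. The right side of (5.2) therefore equals $\lim_\ell\mathcal P(\pi_\ell)=\mathcal F(m,m\beta)$. This value does not depend on the subsequence. ∎

We now show that
$$\Phi_m>\Phi(\beta)\quad\Longrightarrow\quad\Phi_m\ge\mathcal F(m,m\beta)/m.\tag{5.3}$$
Otherwise choose $\zeta$ with $\Phi(\beta)<\zeta<\Phi_m<\mathcal F(m,m\beta)/m$. Infinitely many $n$ satisfy $\Lambda_n\ge m\zeta n$. By Proposition 5.1, for every large such $n$ we have $\Lambda_{n+1}-\Lambda_n\ge m\zeta$. By induction, all large $n$ satisfy $\Lambda_n\ge m\zeta n$. Proposition 5.1 then gives $\Lambda_n/n\to\mathcal F(m,m\beta)$, a contradiction.

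The function $\Phi_m$ is continuous, and $\Phi_{m_0}>\Phi(\beta)=\Phi_1$ by Lemma 3.2. So it takes values above $\Phi(\beta)$ and arbitrarily close to it. By (5.3),
$$\inf_{m_0\le m\le1}\mathcal F(m,m\beta)/m\le\Phi(\beta).$$
This matches Lemma 2.3. The infimum is attained because $\mathcal F$ is continuous, as we show next. ∎

## 6. Zero temperature

From here on, constants may depend on $d$ and $k$.

**Proof of Theorem 2.** Let $T$ be a rooted hypertree cut at depth $\ell$. Give its depth-$\ell$ vertices independent uniform colors $\tau$. Let $Z_T(\tau)$ be the partition function with this boundary condition, and put $M(T)=\mathbb E_\tau Z_T(\tau)^m$.

By induction, the survey at the root is the law of the root marginal when $\tau$ is weighted by $Z_T(\tau)^m$. Moreover $z_v=M(T)/\prod_{a,j}M(T_{aj})$, where the $T_{aj}$ are the subtrees below the root. The quantity $z_e$ is the analogous ratio for $k$ trees joined by an edge.

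The value $Z_T(\tau)^m$ lies between $e^{-y\min H}$ and $2^{m|T|}e^{-y\min H}$, where the minimum is over extensions of $\tau$. So $M(T)$ extends continuously to $(m,y)\in[0,1]\times(0,\infty]$. Since $T$ is 2-colorable, $|\ln M(T)|\le|T|\ln2$. By dominated convergence, $\mathcal P(\pi_\ell)$ extends continuously.

For symmetric surveys, $z_v\ge2^{-D}$ and $z_e\ge1/4$. By (4.1), both integrands are 1-Lipschitz in each argument; the integrand of $z_e$ is $\|(x_k(s)^mf_s)_s\|$. Hence (5.1) gives $|\mathcal P(\pi_\ell)-\mathcal F|\le C2^{-\ell/2}$, uniformly in $m$ and in $y\ge y_-$. So $\mathcal F$ extends continuously to the compact set $[0,1]\times[y_-,\infty]$, and it is bounded.

Theorem 1 gives $\Phi(\beta)/\beta=\min_{y_-\le y\le\beta}\mathcal F(y/\beta,y)/y$. Let $\beta\to\infty$. ∎

At $(m,y)=(0,\infty)$, $M(T)$ is the probability that $\tau$ extends to a proper coloring. Let $X$ be the probability, given this event, that the root is forced to be $+$. An edge forbids the color $s$ exactly when all its children are forced to be $s$. Inclusion–exclusion gives
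$$z_v=2P_1-P_2,\qquad X=(P_1-P_2)/z_v,\qquad z_e=1-2\prod_jX_j.$$
Thus $\Sigma_\ell(d)\to\Sigma(d)=\mathcal F(0,\infty)$.

**Lemma 6.1.** $\mathcal F(m,y)$ is nonincreasing in $y$.

*Proof.* By continuity assume $m>0$. Constants in this proof may also depend on $m$ and $\beta$. Let $\pi,\pi'$ be the fixed points at $\beta$ and $\beta+\delta$, with $0<\delta<1$. Both are good at $\beta$.

The functions $\|F\|^{\pm1}$, $F_s/\|F\|$ and the integrand of $z_e$ are smooth in $\beta$ and the inputs. Their partial derivatives of order at most two are bounded by $C^{D+1}$. Also $|x-x'|\le\mathsf d(x,x')/m$. So (5.1) gives $\mathcal W_2(\pi,\pi')\le2^{-1/2}\mathcal W_2(\pi,\pi')+O(\delta)$, that is, $\mathcal W_2(\pi,\pi')=O(\delta)$.

Put $\phi(t)=\mathcal P_\beta((1-t)\pi+t\pi')$. Then $\phi''$ is an expected sum of mixed differences of $\ln z_v$ or $\ln z_e$ in two independent input surveys. Each difference is at most $C^{D+1}$ times the product of the two $\mathcal W$-distances. Hence $\phi''=O(\delta^2)$.

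Let $z_v^{(a)}$ and $Q^{(a)}$ be computed with edge $a$ omitted. Directly from the definitions,
$$z_v=z_v^{(a)}\,z_e(Q^{(a)},Q_{a1},\dots,Q_{a,k-1}).$$
Use this identity, the Poisson law of $D$, and $\mathsf T\pi=\pi$. The vertex term then contributes $d(k-1)$ times the variation of $\mathbb E\ln z_e$ in one argument to $\phi'(0)$. The edge term cancels this exactly, so $\phi'(0)=0$.

The same identity shows that the derivative of $\mathcal P_\beta(\pi)$ in $\beta$, with $\pi$ held fixed, is $\frac dk\mathbb E\,\partial_\beta\ln z_e\le0$. So the continuous function $\beta\mapsto\mathcal F(m,m\beta)$ has a nonpositive right derivative everywhere. ∎

By Theorem 2 and Lemma 6.1, for $\rho>2/3$ we have $E_*(d)>0$ if and only if $\Sigma(d)<0$. The function $E_*$ is nondecreasing. It vanishes for $\rho\le0.69$ by Lemma 2.2. It is positive at $\rho=1$, because there $\Phi\le A<0$ for large $\beta$. Therefore
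$$E_*(d)=0\ \text{ for }d<d_*,\qquad E_*(d)>0\ \text{ for }d>d_*.$$
Theorem 3 now follows from concentration of $\min H$ and the next lemma.

## 7. From zero energy to colorability

**Lemma 7.1.** If $E_*(d')=0$ and $d<d'$, then $G_n$ at degree $d$ is 2-colorable w.h.p.

*Proof.* Let uniform $k$-tuples arrive at the times of a rate-one Poisson process. Put $M=d'n/k$. Let $\tau_r$ be the minimum of $M$ and the first time at which $\min H>r$.

Fix $r$. Say that added edges *kill* a hypergraph if afterwards $\min H>r$. When $\min H=r$, write $u\sim v$ if $\sigma_u=\sigma_v$ in every minimizer. Put $p_j=\sum_B(|B|/n)^j$, summed over the equivalence classes $B$. When $\min H<r$, put $p_j=0$.

Then $p_j$ is the probability that a uniform $j$-tuple, added as an edge, kills. Bounding the largest class, and using Jensen's inequality,
$$p_k\le p_2\,p_k^{1-2/k},\qquad p_{k-1}\le p_k^{(k-2)/(k-1)}.\tag{7.1}$$

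For $1\le t\le M$, let $p_j^{(t)}$ be the value of $p_j$ at time $\tau_r-t$, or $0$ if that time is negative. We claim that, uniformly in $n$ and $r$,
$$\mathbb Ep_k^{(t)}\le Ct^{-4/3}.\tag{7.2}$$
Once $p_k>x$, killing edges arrive at rate at least $x$. So $\mathbb P(p_k^{(t)}>x)\le e^{-xt}$. Taking $x=t^{-0.9}$ and using (7.1), it suffices to prove $\mathbb Ep_2^{(t)}\le Ct^{-1/2}$. We may assume $t$ is large.

**The bound on $p_2$.** Fix distinct vertices $u,v$; coinciding pairs contribute only $1/n=O(1/t)$. Let $G'_s$ be the process of edges avoiding both vertices, and let $\tau'\ge\tau_r$ be its analogue of $\tau_r$. Put $L=\lceil t^{1/10}\rceil$.

Except with probability $O(1/t)$, at most $L$ edges meet $\{u,v\}$ before time $M$, each in exactly one entry. Delete those entries and pad the list to length $L$. This gives $L$ uniform $(k-1)$-tuples on the other vertices, independent of $G'$.

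If $u\sim v$ at time $\tau_r-t$, then these tuples kill $G'_{\tau'-t}$. Otherwise a surviving coloring would extend to a minimizer with $\sigma_u\ne\sigma_v$. Let $P(s)$ be the probability that $L$ fresh $(k-1)$-tuples kill $G'_s$, with $P(s)=0$ for $s<0$. We have shown
$$\mathbb Ep_2^{(t)}\le\mathbb EP(\tau'-t)+O(1/t).$$

The second inequality in (7.1) implies $p_{k-1}\le1-(1-p_k)^L+O(L^{2-k})$. To check this, split at $p_k=(2/L)^{k-1}$ and $p_k=L^{-1/2}$. Replace the $L$ short tuples one at a time, conditioning on all the others. It follows that $L^2$ fresh $k$-tuples kill $G'_s$ with probability at least $P(s)-O(1/t)$.

Once $P(s)>t^{-1/2}$, each later block of $L^2$ edges therefore kills $G'_s$ independently with probability at least $t^{-1/2}/2$. Except with probability $e^{-\Omega(t)}$, at least $\Omega(t^{4/5})$ blocks arrive within time $t$. Hence $\mathbb P(P(\tau'-t)>t^{-1/2})\le e^{-\Omega(t^{3/10})}$. This proves the bound on $p_2$, and with it (7.2).

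**Summing the delays.** Suppose $\tau_{r+1}-\tau_r>t$. A minimizer at time $\tau_r+t$ has exactly $r+1$ monochromatic edges, all present by time $\tau_r$.

Remove one such edge $a$ from the process, and let $\tau_r^{-a}$ be the new value of $\tau_r$. Then $\tau_r^{-a}>\tau_r+t$, so $a$ kills the reduced process at time $\tau_r^{-a}-t$. By the Mecke formula, the expected number of edges arriving before $M$ with this last property is $M\,\mathbb Ep_k^{(t)}$. Therefore
$$\mathbb P(\tau_{r+1}-\tau_r>t)\le\frac{Cn}{r+1}\,t^{-4/3}.$$

Integrating over $t$ and summing over $r$ gives $\mathbb E(\tau_{\lfloor\delta n\rfloor}-\tau_0)\le C\delta^{1/4}n$ for $0<\delta<1$. Since $E_*(d')=0$, we have $\tau_{\lfloor\delta n\rfloor}=M$ w.h.p. for every such $\delta$. Hence $\tau_0/M\to1$ in probability. For $d<d''<d'$, the hypergraph $G_n$ can be coupled inside the process at time $d''n/k$, so it is 2-colorable w.h.p. ∎

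For NAE-SAT the same proof applies to the $2n$ literals in place of the vertices, with $u,v$ literals of distinct variables. This completes the proof of Theorem 3 in both models.
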